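\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GO}{\mathrm{G}/\mathrm{O}}
\newcommand{\id}{\mathrm{id}}
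\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\hq}{/\!\!/}

\newtheorem*{nthm}{Theorem}
\newtheorem*{nprop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title[Spaces of Ricci positive metrics]{Spaces of Ricci positive metrics with infinitely many nontrivial rational homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of Riemannian metrics of positive Ricci curvature on $S^d$ has nontrivial rational homotopy groups in infinitely many degrees whenever $d\ge23$, and likewise for $\bfH P^n$ with $n\ge6$ and for $\bfC P^n$ with $n\ge13$ odd. Bundles over spheres with nontrivial $\hat A$-genus can reach only finitely many degrees. We use instead free actions of cyclic groups of large prime order, surgery theory, and eta invariants.
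\end{abstract}

\maketitle

Botvinnik--Ebert--Randal-Williams \cite{BERW} proved that the space $\cR^{\scal>0}(M)$ of positive scalar curvature metrics on a closed spin manifold of dimension $d\ge6$ is either empty or has nontrivial rational homotopy groups in infinitely many degrees. Their argument rests on the Gromov--Lawson surgery theorem, for which no general analogue is known in positive Ricci curvature, and much less is known about the subspace $\cR^{\Ric>0}(M)$.

Crowley--Schick--Steimle \cite{CSS} found $2$-torsion in infinitely many of its homotopy groups. Rationally, there are results on path components \cite{Wraith,Dessai}, and results in low degrees for manifolds with a product of spheres as a connected summand \cite{BEW,FR}. Krannich--Kupers--Randal-Williams \cite{KKRW} showed that $\pi_3(\cR^{\Ric>0}(\bfH P^2))\otimes\bfQ\ne0$ by combining a bundle over a sphere having nontrivial $\hat A$-genus with an argument of Hitchin \cite{Hitchin}. This has been extended to other manifolds, in degrees below their dimension, by Frenck \cite{Frenck} and Mandal--Sarkar \cite{MS}. The method has a built-in limit: no such bundle exists if the base has more than twice the dimension of the fibre \cite[Lemma 2.3]{Wiemeler}, or if the fibre is a sphere \cite[Proposition 1.9]{HSS}. As far as we know, there was no closed manifold $M$ for which $\cR^{\Ric>0}(M)$ was known to have rational homotopy in infinitely many degrees. We show that the most basic examples do.

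\begin{nthm}
Let $M$ be $S^d$ with $d\ge23$, or $\bfH P^n$ with $n\ge6$, or $\bfC P^n$ with $n\ge13$ odd. There is a metric $g\in\cR^{\Ric>0}(M)$ such that
\[\pi_i(\cR^{\Ric>0}(M);g)\otimes\bfQ\neq0\quad\text{for infinitely many }i.\]
If $M$ is a sphere, then $g$ may be taken to be the round metric.
\end{nthm}

\begin{nrem}
The proof applies to every $\Diff(M)$-invariant space of metrics between $\cR^{\Ric>0}(M)$ and $\cR^{\scal>0}(M)$. It does not say in which degrees the groups are nontrivial (see Remark~\ref{rem:limits}).
\end{nrem}

The idea is as follows. Words in the two groups of gauge transformations of $S^{13}\times S^9$ give twisted $23$-spheres with Ricci positive metrics, and all of these are parametrised by a space of finite type. For a large prime $p$, many of them carry free isometric $\bfZ/p$-actions. By comparing the eta invariants of the signature and Dirac operators, we find many such metrics on one lens space which are distinguished by the Dirac operator. If the rational homotopy groups vanished in high degrees, there would be too many.

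Several ingredients have predecessors. Detecting rational classes by free $\bfZ/p$-actions for large $p$, together with Kupers' finiteness theorem \cite{Kupers}, is an idea of Galatius--Randal-Williams \cite{GRW}. Eta invariants were used to distinguish positive scalar curvature metrics in \cite{BG}. Our twisted spheres are boundaries of plumbings in the sense of Milnor \cite{Milnor}, whose Ricci curvature was studied by Wraith \cite{Wraith}. Slowly varying cross-sections go back to Perelman \cite{Perelman} (see also \cite{CN}), and raising the dimension by looping is used in \cite{BERW}.

\subsection*{Proof of the Theorem}

We abbreviate ``positive scalar curvature'' to psc. Let $\bfT\subset\Sp(6)$ be the maximal torus. It acts on $W=\bfH^6=\bfC^{12}$ with weights $\pm y_1,\dots,\pm y_6$, and hence on each $M$ in the Theorem, viewed as the sphere of $W\oplus\bfR^j$ or the projective space of $W\oplus\bfH^j$ or $W\oplus\bfC^j$. These manifolds are spin, and the actions lift to the spin structures because $\Sp(6)$ is simply connected.

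We write $\cR(M)\to B\bfT$ for the Borel construction of $\cR^{\Ric>0}(M)$. An invariant metric gives it a section, and on spheres we use the round one. For a fibration $Y\to B\bfT$ with section, $\Omega Y$, $Y\langle k\rangle$ and $\tau_{\le k}Y$ denote the \emph{fibrewise} loop space, $k$-connected cover and Postnikov truncation. We first construct a map $F\to\cR(S^{23})$ over $B\bfT$ and reduce the Theorem to a Proposition about $F$.

\subsection*{Closing up cylinders}

By a \emph{cap} we mean a linear disc bundle with a metric $dt^2+g^t$, where $t\in[0,2]$ is the distance from the zero section, such that
\begin{enumerate}
\item the metric extends smoothly as a product for $t\ge2$;
\item it is Ricci positive for $t<2$, and so is the boundary metric;
\item $\Ric(\partial_t,X)=0$ for all $X$ tangent to the level sets of $t$.
\end{enumerate}
Fix a smooth function $\theta$ with $\theta(t)=\sin t$ near $0$, with $\theta''<0$ on $(0,2)$, and with $\theta=1$ on $[2,\infty)$. Give the disc $D^a$ the metric $dt^2+\theta^2g_{S^{a-1}}$. Then $D^a$ and $D^a\times S^b$ are caps for $a\ge3$ and $b\ge2$. By O'Neill's formula, so is the complement $(S^{d-1}\times D^e)/S^{e-1}$ of a disc in a complex ($e=2$) or quaternionic ($e=4$) projective space of real dimension $d\geq 8$; compare \cite{Cheeger}. Its boundary is a Berger sphere, which is joined to the round sphere through Berger metrics of positive curvature.

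Let $g_\sigma$, $\sigma\in[0,1]$, be a smooth path of Ricci positive metrics on a closed $n$-manifold. Suppose that it is constant near the ends and that $g_0$ and $g_1$ are the boundary metrics of two caps. For large $L$ we join the caps by a cylinder, so that $t$ ranges over $[0,\pi L]$, and we put $r=L\sin(t/L)$. On the cylinder we set $g^t=g_{\sigma(t)}$. Here $\sigma=3\log r/\log L-1$ on the interval where $t\le\pi L/2$ and $L^{1/3}\le r\le L^{2/3}$, while $\sigma=0$ before this interval and $\sigma=1$ after it. On the resulting closed manifold we consider the metrics
\[\bar g_\beta=dt^2+\psi^2g^t,\qquad \psi=(1+r^2)^{\beta/2}.\]
They are smooth, as $\psi$ is even and equal to $1$ at both zero sections.

\begin{lem}\label{lem:geom}
There is an $\alpha>0$, depending only on the caps, such that the following hold for all large $L$, uniformly for compact families of paths.
\begin{enumerate}
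\item The metric $\bar g_\alpha$ is Ricci positive.
\item For $0\le\beta\le\alpha$, the metric $\bar g_\beta$ is psc, and its Ricci curvature is positive in directions tangent to the level sets of $t$.
\item If the path is constant at $S^a$ with caps $D^{a+1}$, or at $S^a\times S^b$ with caps $D^{a+1}\times S^b$ and $S^a\times D^{b+1}$, then $\bar g_\alpha$ is joined to the round metric by Ricci positive metrics invariant under the orthogonal groups of the factors.
\end{enumerate}
\end{lem}

\begin{proof}
Put $E=\frac12(g^t)^{-1}\partial_tg^t$. The level sets have shape operator $S=(\psi'/\psi)\id+E$, and for $X$ tangent to them we have
\begin{align*}
\Ric(\partial_t,\partial_t)&=-n\psi''/\psi-2(\psi'/\psi)\tr E-\tr(E'+E^2),\\
\Ric(\partial_t,X)&=(\operatorname{div}E-d\tr E)(X),\\
\Ric(X,X)&=\Ric_{g^t}(X,X)-\langle (S'+\tr(S)S)X,X\rangle.
\end{align*}
Moreover
\[-\frac{\psi''}{\psi}=\beta\left(\frac{(r')^2((1-\beta)r^2-1)}{(1+r^2)^2}+\frac{r^2}{L^2(1+r^2)}\right)\quad\text{and}\quad (r')^2+\frac{r^2}{L^2}=1.\]
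So for $\beta\le\frac14$ and $r\ge\frac32$ there are absolute constants $c,c'>0$ with $c\beta/r^2\le-\psi''/\psi\le c'\beta/r^2$, and also $|\psi'/\psi|\le\beta/r$.

On the part of the cylinder where $g^t$ equals $g_0$ or $g_1$, we have $E=0$ and $\psi\le2r$. This gives (i) and (ii) there if $\alpha$ is small. Where $\sigma$ varies, put $\epsilon=1/\log L$. Then $|E|_{C^1}=O(\epsilon/r)$ and $|E'|=O(\epsilon/r^2)$, so for unit vectors $X$,
\[\Ric(\partial_t,\partial_t)\ge\frac{nc\beta-O(\epsilon)}{r^2},\quad \Ric(\partial_t,X)=\frac{O(\epsilon)}{r\psi},\quad \Ric(X,X)\ge\frac{\delta}{\psi^2}-\frac{O(1)}{r^2},\]
where $\delta>0$ is a lower Ricci bound for the path. On this part $r\ge L^{1/3}$, so $\psi/r\to0$ as $L\to\infty$, and (i) and (ii) follow.

On a cap the metrics converge smoothly as $L\to\infty$, so we may take $r=t$. The mixed Ricci curvature vanishes. For small $\beta$ the tangential Ricci curvature is positive by continuity, and so is the radial one outside any given neighbourhood of $t=2$. At $t=2$ we have $\tr E=0$. Hence on a neighbourhood independent of $\beta$, the first two terms of $\Ric(\partial_t,\partial_t)$ add up to at least a positive multiple of $\beta$. The third term is the radial Ricci curvature of the cap, which is nonnegative. This proves (i) and (ii).

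In the first case of (iii) the warping function is concave by (i), and we interpolate linearly to $L\sin(t/L)$. In the second case, let $(f_1^s,f_2^s)$ interpolate linearly between the warping functions of $\bar g_0$ and those of a round metric, namely $2L\sin(t/2L)$ and $2L\cos(t/2L)$. For $s>0$ both functions are strictly concave, one increasing and one decreasing, so they define a Ricci positive metric. Now interpolate linearly between the \emph{logarithms} of the warping functions of $\bar g_\alpha$ and those of $(f_1^s,f_2^s)$. For $s=0$ this is the path $\bar g_\beta$, so by (ii) the tangential Ricci curvature stays positive if $s>0$ is small. The radial Ricci curvature $-af_1''/f_1-bf_2''/f_2$ is a concave function of $(\log f_1,\log f_2)$, so it stays positive too.
\end{proof}

We apply the lemma to families, and to bundles over $[0,1]$ with fibrewise metrics. This involves choosing a trivialisation along the interval, a smoothing of the path, and a large $L$ depending continuously on the parameters. All of these choices are contractible, and we suppress them.

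\subsection*{The index}

For psc metrics $h_0,h_1$ on a closed spin manifold $E$ of odd dimension, let $\ind(h_0,h_1)$ be the Atiyah--Patodi--Singer index of the Dirac operator on $E\times[0,1]$ \cite{APS}. In even dimensions we set it to zero. It is an isotopy invariant, and it satisfies $\ind(h_0,h_1)+\ind(h_1,h_2)=\ind(h_0,h_2)$. By the Lichnerowicz formula and bordism invariance of the index, it vanishes if both metrics extend to psc metrics on the same spin nullbordism. Metrics on manifolds with boundary are always products near the boundary.

Suppose $P,Q,R$ are psc manifolds with the same boundary $Y$. Attach their products with an interval to alternate sides of $Y\times H$, where $H$ is a large right-angled hexagon. Up to lengthening collars, this gives a psc bordism
\begin{equation}\label{eq:hex}
(P\cup-Q)\sqcup(Q\cup-R)\ \sim\ P\cup-R.
\end{equation}
In particular we have \emph{excision}: the index of two metrics on $P\cup-Q$ which agree on $Q$ does not change if $Q$ is replaced by $R$.

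A map from a closed stably framed manifold $B$ to $\cR(M)$ gives an $M$-bundle $E\to B$ with two fibrewise psc metrics, one of which comes from the section. Choosing connections and scaling up a metric on $B$, we obtain two psc metrics on $E$. Their index is a bordism invariant. As rational framed bordism is rational homology, this defines an inhomogeneous class
\[\nu\in H^*(\cR(M),B\bfT;\bfQ).\]
For $M=S^{23}$ there is also the family index $\iota$ of $M\times[0,1]$, a class in complex $K$-theory defined over every finite complex mapping to $\cR(S^{23})$. The family index theorem for manifolds with boundary \cite{BC90} and the adiabatic limit formula for eta invariants \cite{BC89} give $\nu=\pm\ch(\iota)$.

\subsection*{A space of cylinders}

Let $N=S^{13}\times S^9$ and $K=\SO(14)\times\SO(10)$. We split $W$ into complex subspaces with weights
\[(y_1,y_2,y_3,y_4,-y_2,-y_3,-y_4)\quad\text{and}\quad(-y_1,y_5,-y_5,y_6,-y_6).\]
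This gives a homomorphism $\bfT\to K$, and it exhibits $S^{23}=S(W)$ as the union of $N\times I$ and the caps $A=D^{14}\times S^9$ and $A'=S^{13}\times D^{10}$.

Let $\cG_1\supset K$ be the identity component of the group of diffeomorphisms $(v,u)\mapsto(\phi(u)v,Ru)$ of $N$, where $\phi\colon S^9\to\SO(14)$ is smooth and $R\in\SO(10)$. An $\SO(14)$-connection $\nabla$ on $N\to S^9$ and a number $\mu\in(0,1]$ determine a connection metric on $N$, with unit base and with fibres of radius $\mu$. For $\nabla$ in a compact set and $\mu$ small, this metric is Ricci positive \cite[9.70]{Besse}.

Let $\cE_1$ be the $\cG_1$-space of pairs $(\nabla,\mu)$ whose metric is Ricci positive and remains so when $\mu$ is decreased. It contains a $K$-fixed point $e$, the product of the unit spheres. By first decreasing $\mu$ and then interpolating connections linearly, we see that $\cE_1$ is weakly contractible, as is the fixed set of any finite subgroup of $K$. Define $\cG_2$ and $\cE_2$ by exchanging the roles of the two spheres, and let $X$ be the homotopy pushout of
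\[\cE_1\hq\cG_1\longleftarrow BK\lra\cE_2\hq\cG_2.\]
It carries an $N$-bundle with a fibrewise Ricci positive metric, which is the product metric over $BK$. The three spaces above are simply connected and have finitely generated homology groups. So the same holds for $X$, and its homotopy groups are finitely generated.

For $b\in B\bfT$, a loop in $X$ based at the image of $b$ determines an $N$-bundle $C$ over an interval, with both ends identified with the fibre $N_b$. Let $F_b$ be the homotopy fibre of the resulting map
\[\Omega_bX\lra\BDiff_\partial(N_b\times I).\]
Thus a point of $F_b$ is a loop together with a diffeomorphism $C\cong N_b\times I$ relative to the boundary, which need not preserve levels. These spaces form a fibration $F\to B\bfT$. Under concatenation it is a fibrewise grouplike, homotopy associative $H$-space, whose unit section consists of the constant loops.

Closing up $C$ with $A$ and $A'$ as in Lemma~\ref{lem:geom} gives a map $F\to\cR(S^{23})$ over $B\bfT$. By part (iii) of that lemma we may assume that it preserves sections. We pull back $\nu$ and $\iota$ along it. By part (ii), we may compute them with the metrics $\bar g_0$, for which concatenation is stacking of cylinders. Additivity and excision for the index then show that the fibrewise squaring map $q\colon F\to F$ satisfies $q^*\nu=2\nu$.

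\begin{lem}\label{lem:finite}
The fibre of $F$ has finitely many components and finitely generated abelian homotopy groups.
\end{lem}

\begin{proof}
It suffices to show that $\pi_i\Diff_\partial(N\times I)$ is finitely generated for $i\ge1$ and finite for $i=0$. For the first claim we use the fibre sequence
\[\Diff_\partial(N\times I)\lra\Diff(S^{23})\lra\Emb(A\sqcup A',S^{23}).\]
The homotopy groups of the middle term are finitely generated by Kupers' theorem \cite[Corollary B]{Kupers}. The handles of $A\sqcup A'$ have codimension at least $3$, so the connectivity of the map from the embedding space to the stages of its Taylor tower tends to infinity \cite{GW,GK}. The first stage and the layers of this tower are section spaces over finite CW pairs. Their fibres are the frame bundle of $S^{23}$ and total homotopy fibres of cubes of configuration spaces of $S^{23}$, whose homotopy groups are finitely generated. Hence $\pi_i\Emb(A\sqcup A',S^{23})$ is finitely generated for $i\ge2$, and the first claim follows.

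By Cerf's theorem \cite{Cerf}, $\pi_0\Diff_\partial(N\times I)$ is the group of pseudoisotopy classes. It therefore lies in an exact sequence between the structure group $\cS_\partial(N\times I^2)$ and $\pi_1(\Map(N,N);\id)$. The latter is finite since $H^8(N)=H^{12}(N)=0$. The former is finite by the surgery exact sequence \cite[Chapter 10]{Wall}: we have $L_{25}(\bfZ)=0$, and $[\Sigma^2N_+,\GO]$ has rank one and maps nontrivially to $L_{24}(\bfZ)\cong\bfZ$.
\end{proof}

The main point is that the index survives to every connected cover.

\begin{nprop}
For every $k\ge1$, the class $\nu$ is nonzero in $H^*(F\langle k\rangle;\bfQ)$.
\end{nprop}

To pass to higher dimensions we need to loop this statement.

\begin{lem}\label{lem:loop}
Let $Y\to B\bfT$ be a fibration with section whose fibre is a simply connected $H$-space with finitely generated homotopy groups. Let $q$ be a fibrewise self-map which preserves the section and acts by $2$ on these groups. If $x\in H^*(Y,B\bfT;\bfQ)$ is nonzero and $q^*x=2x$, then its cohomology suspension $\Omega x\in H^{*-1}(\Omega Y,B\bfT;\bfQ)$ is nonzero.
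\end{lem}

\begin{proof}
The rational cohomology of the fibre is a free graded-commutative algebra. On the $i$th quotient of the filtration by powers of the augmentation ideal, $q^*$ acts by $2^i$. So the generalised $2$-eigenspace maps isomorphically to the indecomposables, and the same holds for the fibre of $\Omega Y$. The cohomology suspension is an isomorphism on indecomposables. It thus induces an isomorphism between the generalised $2$-eigenspaces in the two relative Serre spectral sequences, and hence between those in their abutments.
\end{proof}

\begin{proof}[Deduction of the Theorem]
Let $d=\dim M$ and $j=d-23$. If $j>0$, then $M$ is equivariantly the union of a disc, a cylinder on $S^{d-1}$, and a second cap. Lemma~\ref{lem:geom} gives a map $s\colon\Omega\cR(S^{d-1})\to\cR(M)$. In the projective cases we follow each loop by the fixed path of Berger metrics, and we let the section $g$ be the image of the constant loop. For spheres we may take $g$ to be round, by Lemma~\ref{lem:geom}(iii).

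Consider a map $B\to\Omega\cR(S^{d-1})$, with underlying sphere bundle $E\to B$. After deforming $\alpha$ to $0$, the two metrics which define $s^*\nu$ on $B$ differ only on $E\times I$. By excision we may replace the complement by a second copy of $E\times I$. This yields the index of the adjoint family over $B\times S^1$, so $s^*\nu=\pm\Omega\nu$.

Iterating this, for $k>j+1$ we get a section-preserving map $\Omega^j(F\langle k\rangle)\to\cR(M)$ which pulls $\nu$ back to $\pm\Omega^j\nu$. This class is nonzero by the Proposition and $j$ applications of Lemma~\ref{lem:loop}. The source has $(k-j)$-connected fibres, so the map lifts to $\cR(M)\langle k-j\rangle$. If $\pi_i(\cR^{\Ric>0}(M);g)\otimes\bfQ$ vanished for all $i>k-j$, then the fibres of $\cR(M)\langle k-j\rangle$ would be rationally acyclic. Its rational cohomology relative to the section would then be zero, which is a contradiction. As $k$ is arbitrarily large, the Theorem follows.
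\end{proof}

It remains to prove the Proposition.

\subsection*{Cyclic group actions}

Call a prime $p$ \emph{admissible} if the polynomial $(z^2+z+1)((z^2-1)^5+z^2)$ splits into linear factors over $\bfF_p$. There are infinitely many such primes, and from now on $p$ is a large one. Let $\Gamma=\bfZ/p$, let $\zeta=e^{2\pi i/p}$, and let $\omega\in\bfF_p$ be a primitive cube root of unity. We describe a unitary representation of $\Gamma$ by its weights $w\in\bfF_p$, where the generator acts on a line of weight $w$ by $\zeta^w$. For $s,t\in\bfF_p^\times$ we put
\[V_{s,t}=(1,\,s,\omega s,\omega^2s,\,t,\omega t,\omega^2t),\qquad V=V_{1,-1},\qquad U=(-1,1,-1,1,-1).\]
We also let $U'=(u_1,\dots,u_5)$, where the $u_i^2$ are the roots of $(z-1)^5+z$ and the signs are chosen so that $\prod u_i=-1$. All these representations are free away from the origin. The pair $(V,U)$ is the restriction of our splitting of $W$ along the homomorphism $\Gamma\to\bfT$ given by $y=(1,1,\omega,\omega^2,1,1)$.

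Write $H^*(B\Gamma;\bfZ)=\bfZ[x]/(px)$. The total Pontrjagin class of $V_{s,t}$ is $(1+x^2)(1+s^6x^6)(1+t^6x^6)$, so its classes $p_1$ and $p_2$ do not depend on $s$ and $t$. The representations $U$ and $U'$ have the same Euler class and the same $p_1,p_2,p_3$, while $p_4(U')-p_4(U)=x^8$.

\begin{lem}\label{lem:gauge}
Let $Z$ be one of the representations above. Let $Y$ and $Y'$ be two of them which have equal dimension, and whose Euler and Pontrjagin classes agree in degrees $\le\dim_\bfR Z$. If $p$ is large, there is a smooth equivariant map from $S(Z)$ to the space of oriented isometries $Y\to Y'$ which is nonequivariantly nullhomotopic.
\end{lem}

\begin{proof}
The quotient $B=(S(Z)*\Gamma)/\Gamma$ of the join is a skeleton of $B\Gamma$ of dimension $\dim_\bfR Z\le14$, and its reduced homology is $p$-torsion. Let $2n=\dim_\bfR Y$. The Euler and Pontrjagin classes give a map
\[B\SO(2n)\lra K(\bfZ,2n)\times\textstyle\prod_{i<n}K(\bfZ,4i),\]
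whose fibre is simply connected and has finite homotopy groups. For large $p$, those in degrees $\le14$ have order prime to $p$. By obstruction theory, the bundles over $B$ associated to $Y$ and $Y'$ are then isomorphic. An isomorphism is an equivariant map from $S(Z)*\Gamma$ to the space of oriented isometries. Its restriction to $S(Z)$ extends over a cone, and can be approximated by a smooth equivariant map.
\end{proof}

Regard a pair such as $(V,U)$ as a homomorphism $\Gamma\to K$. By the lemma, consecutive terms in the cycle
\begin{equation}\label{eq:cycle}
(V,U)\xrightarrow{\ 1\ }(V_{s,t},U)\xrightarrow{\ 2\ }(V_{s,t},U')\xrightarrow{\ 1\ }(V,U')\xrightarrow{\ 2\ }(V,U)
\end{equation}
are conjugate by a gauge transformation $\gamma\in\cG_i$, where $i$ is the label of the arrow. Choose such a $\gamma$, and choose a path of $\Gamma$-fixed points of $\cE_i$ from $e$ to $\gamma^{-1}e$. We obtain a free $\Gamma$-cylinder $N\times I$ with a path of invariant Ricci positive metrics, whose far end is identified with $N$ via $\gamma$. We call this a \emph{move of type $i$}. On Borel constructions, it gives a homotopy in $\cE_i\hq\cG_i\subset X$ between the two maps $B\Gamma\to BK$.

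Let $\cW$ be the free group on symbols $[s,t]$ for $s,t\in\bfF_p^\times$. Concatenating the cycles \eqref{eq:cycle} and their reverses, we assign to every word $w$ a $\Gamma$-cylinder $C_w$ from $(V,U)$ to itself, and a family of loops in $X$ parametrised by $B\Gamma$. The cylinder $C_w$ is the mapping cylinder of an equivariant diffeomorphism $\gamma_w$ of $N$, which is nonequivariantly isotopic to the identity.

For a closed spin $23$-manifold $Y$ with a free $\Gamma$-action and an invariant psc metric, let $\eta(Y)$ and $\rho(Y)$ be the equivariant eta invariants of the Dirac and signature operators, evaluated at the generator. We normalise them so that the index theorem \cite{APS,Donnelly} reads as follows. If $Y$ bounds a spin $\Gamma$-manifold with isolated fixed points and tangent representations $T_i$, then the characters of the Dirac index and of the signature, at the generator, are $\sum a(T_i)-\eta(Y)$ and $\sum\ell(T_i)-\rho(Y)$. Here
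\[a(T)=\prod_w\frac1{\zeta^{w/2}-\zeta^{-w/2}},\qquad \ell(T)=\prod_w\frac{\zeta^w+1}{\zeta^w-1},\]
where the products run over the weights of $T$ and $w/2$ is taken in $\bfF_p$. In particular $\eta$ is an invariant of psc isotopy, and a round sphere $S(T)$ has $\eta=a(T)$ and $\rho=\ell(T)$.

For a concatenation of moves $C$, we let $\eta(C)$ and $\rho(C)$ be the invariants of $A\cup C\cup-A$ with the metric $\bar g_0$, where each cap carries the linear action of the adjacent end. We abbreviate $\eta(C_w)$ and $\rho(C_w)$ to $\eta(w)$ and $\rho(w)$.

\begin{lem}\label{lem:eta}
The maps $\eta,\rho\colon\cW\to\bfQ(\zeta)$ are homomorphisms. Up to a universal sign they are given by
\begin{align*}
\eta([s,t])&=(a(V_{s,t})-a(V))\,(a(U)-a(U')),\\
\rho([s,t])&=(\ell(V_{s,t})-\ell(V))\,(\ell(U)-\ell(U')).
\end{align*}
Moreover $\eta(A\cup C_w\cup-A')=\eta(w)+\eta(S(V\oplus U))$.
\end{lem}

\begin{proof}
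Apply \eqref{eq:hex} to pieces $P,Q,R$ which each consist of a cap followed by a cylinder. The bordism is psc and has a free action. Its twelfth homology vanishes, because the pieces are homotopy equivalent to $S^9$ or $S^{13}$ and $H_{11}(N)=0$. So $\eta(P\cup-Q)+\eta(Q\cup-R)=\eta(P\cup-R)$, and likewise for $\rho$. Thus both invariants are additive under concatenation. The last claim follows too, as $A\cup-A'$ is psc isotopic to the round sphere by Lemma~\ref{lem:geom}.

If $C$ is a move of type $1$, its gauge transformation extends over the cap $A$. So $A\cup C\cup-A$ is equivariantly a product $S^{14}\times S^9$. By the definition of $\cE_1$, we can shrink the spheres $S^{13}$, together with the discs they bound, through psc metrics, provided the cylinder is long. Once they are small, their curvature dominates. We can then deform all the connections linearly to the trivial one, and the radius to a constant, through invariant psc metrics. The result has an orientation-reversing isometry commuting with $\Gamma$. Hence $\eta(C)=\rho(C)=0$.

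If $C$ is a move of type $2$ from $T$ to $T'$, the same argument shows that both invariants of $A'\cup C\cup-A'$ vanish. Exchanging the two caps by \eqref{eq:hex} gives $\eta(C)=\pm(a(T)-a(T'))$ and $\rho(C)=\pm(\ell(T)-\ell(T'))$. Now sum over the cycle \eqref{eq:cycle}.
\end{proof}

\subsection*{Separating the two eta invariants}

Let $\cO=\bfZ_p[\zeta]$, let $\sigma_s$ be its automorphism $\zeta\mapsto\zeta^s$, and let $\tau\colon\bfF_p^\times\to\bfZ_p^\times$ be the Teichm\"uller character. In $\cO/p=\bfF_p[\zeta-1]/(\zeta-1)^{p-1}$, the automorphism $\sigma_s$ multiplies the truncated logarithm of $\zeta$ by $s$. Lift this logarithm to an element $\varpi\in\cO$ with $\sigma_s(\varpi)=\tau(s)\varpi$ for all $s$. Then $\varpi$ is a uniformiser, and $\cO=\bigoplus_{i=0}^{p-2}\bfZ_p\varpi^i$ is the decomposition into eigenspaces. Modulo $p$, the element $\zeta^s$ is the truncated exponential of $s\varpi$. So for large $p$, any given number of initial terms in the $\varpi$-adic expansions of $a(T)$ and $\ell(T)$ can be read off from the Taylor expansions of $1/\sinh$ and $\coth$.

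\begin{lem}\label{lem:arith}
For every $J$ there is an $m$ such that, for all large admissible $p$, the homomorphism $\eta$ takes at least $p^J$ values modulo $\varpi^m\cO$ on $\ker\rho\subset\cW$.
\end{lem}

\begin{proof}
Define rational numbers $a_j$ and $\ell_j$ by
\[\sum_{j\ge0}a_jz^{6j}=\prod_{\xi^3=1}\frac{\xi z/2}{\sinh(\xi z/2)},\qquad\sum_{j\ge0}\ell_jz^{6j}=\prod_{\xi^3=1}\frac{\xi z/2}{\tanh(\xi z/2)}.\]
Then $a_0=\ell_0=1$. The second series divided by the first is $\prod\cosh(\xi z/2)$, so $\ell_1-a_1=1/960$. As functions of $z^6$, both series are meromorphic, and each has a unique pole of smallest modulus. This pole is simple and lies at $-(2\pi)^6$. Hence $a_j\sim c\lambda^j$ and $\ell_j\sim c'\lambda^j$, where $\lambda=-(2\pi)^{-6}$ and $c,c'\ne0$. It follows that
\[D_j:=\ell_1\ell_{j-1}a_j-\ell_ja_1a_{j-1}\ \sim\ cc'(\ell_1-a_1)\lambda^{2j-1}\]
is nonzero for all $j\ge j_0$, for some $j_0\geq2$. Put $m=6(j_0+J)$, and take $p>m+2$ so large that $D_j$ is a $p$-adic unit for $j_0\le j<j_0+J$.

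Let $V_s$ be the representation with weights $(s,\omega s,\omega^2s)$. Then $a(V_s)=\sigma_sa(V_1)$ and $\ell(V_s)=\sigma_s\ell(V_1)$. Consider the elements
\[e_j=\tfrac1{p-1}\textstyle\sum_s\tau(s)^{3-6j}[s]\in\bfZ_p[\bfF_p^\times],\]
whose coefficients sum to zero because $3-6j$ is odd. Extend $[s]\mapsto a(V_s)$ and $[s]\mapsto\ell(V_s)$ linearly. Evaluating on $e_j$ projects $a(V_1)$ and $\ell(V_1)$ to an eigenspace of rank one. So for $6j<m$ we have the \emph{exact} formulas
\[a(e_j)=\tilde a_j\varpi^{6j-3},\qquad\ell(e_j)=8\tilde\ell_j\varpi^{6j-3},\]
where $\tilde a_j,\tilde\ell_j\in\bfZ_p$ are congruent to $a_j,\ell_j$ modulo $p$. Identifying $[s,t]$ with $[s]\otimes[t]$, we set
\[n_j=\tilde\ell_1\tilde\ell_{j-1}\cdot e_0\otimes e_j-\tilde\ell_0\tilde\ell_j\cdot e_1\otimes e_{j-1}\ \in\ \cW^{\mathrm{ab}}\otimes\bfZ_p.\]
The coefficients of $n_j$ sum to zero, so the terms $a(V)$ and $\ell(V)$ in Lemma~\ref{lem:eta} do not contribute. We find that $\rho(n_j)=0$ and
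\[\eta(n_j)=\pm\tilde D_j\,\varpi^{6j-6}\cdot\frac{a(U)-a(U')}{\zeta^{1/2}-\zeta^{-1/2}},\qquad\text{where }\tilde D_j\equiv D_j\pmod p.\]

The expansion of $a(U)$ begins with $-\varpi^{-5}\sum_i\hat A_i\varpi^{2i}$, where $\hat A_i$ is evaluated on the elementary symmetric polynomials in the squares of the weights. The same holds for $U'$. These symmetric polynomials agree for $U$ and $U'$, except that the fourth differs by $1$, and the coefficient of $p_4$ in $\hat A_4$ is nonzero. So $a(U)-a(U')$ has valuation $3$ for large $p$. Hence $\eta(n_j)$ has valuation $6j-4$ for $j_0\le j<j_0+J$.

As $\bfZ_p$ is flat, $n_j$ is a $p$-adic limit of integral elements of $\ker\rho$. So there are $w_j\in\ker\rho$ such that $\eta(w_j)$ has valuation $6j-4<m$. The $p^J$ products $\prod w_j^{c_j}$ with $0\le c_j<p$ have distinct values of $\eta$ modulo $\varpi^m\cO$.
\end{proof}

\subsection*{Counting cylinders}

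We next show that $\rho$ nearly determines the diffeomorphism type of $C_w$. We need the following estimate.

\begin{lem}\label{lem:count}
Let $Y$ be a space with finitely many components, whose homotopy groups are finitely generated abelian and vanish in high degrees. There is a $\kappa$ such that, for every $p$, any fibration over $B\Gamma$ with fibre $Y$ has at most $p^\kappa$ homotopy classes of sections.
\end{lem}

\begin{proof}
Lift a section through the Postnikov tower. After choosing a component, the number of lifts at the $i$th stage is at most the order of a group $H^i(\Gamma;\pi_iY)$ with $i\geq1$. Whatever the action on $\pi_iY$, this group is a subquotient of $\pi_iY$ annihilated by $p$.
\end{proof}

Let $\cW_1\subset\ker\rho$ be the subgroup of those $w$ for which $\gamma_w$ is equivariantly pseudoisotopic to the identity. Equivalently, $C_w$ is equivariantly diffeomorphic to $N\times I$ relative to the boundary.

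\begin{lem}\label{lem:surgery}
There is a $\kappa_1$, independent of $p$, such that $\cW_1$ has index at most $p^{\kappa_1}$ in $\ker\rho$.
\end{lem}

\begin{proof}
The action on $N$ is free and $N$ has dimension $22$. So the equivariant homotopy class of $\gamma_w$ is determined by a section of a fibration over $B\Gamma$, whose fibre is the identity component of $\Map(N,\tau_{\le23}N)$. By Lemma~\ref{lem:count}, we may restrict to the subgroup of those $w\in\ker\rho$ for which $\gamma_w$ is equivariantly homotopic to the identity.

A choice of such a homotopy gives a homotopy equivalence $C_w/\Gamma\to N/\Gamma\times I$ which is the identity on the boundary. It is simple, as both sides are products on one of their ends. It therefore defines an element of the structure set $\cS^s_\partial(N/\Gamma\times I)$. Words that give the same element lie in the same coset of $\cW_1$, so it suffices to count the elements which arise. For this we use the surgery exact sequence
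\[L^s_{24}(\bfZ[\Gamma])\lra\cS^s_\partial(N/\Gamma\times I)\lra[N/\Gamma,\Omega(\GO)].\]
The cohomology of $N$ vanishes in degrees congruent to $3$ modulo $4$, so $[N,\Omega(\GO)]$ is finite. Applying Lemma~\ref{lem:count} to $\Map(N,\tau_{\le23}\Omega(\GO))$ bounds the number of normal invariants by a fixed power of $p$.

Suppose that $w$ and $w'$ give the same normal invariant. Then there is a normal bordism between their structures, with some surgery obstruction $z\in L^s_{24}(\bfZ[\Gamma])$. Attach two copies of $A\times I$ to its $\Gamma$-cover. This gives a free $\Gamma$-bordism from $A\cup C_w\cup-A$ to $A\cup C_{w'}\cup-A$, with a degree one map to $S^{14}\times S^9\times I$. The target has no homology in degree $12$, so the $\Gamma$-signature of this bordism is the multisignature of $z$. Its character at the generator is $\pm(\rho(w)-\rho(w'))=0$. By Galois conjugation, the multisignature of $z$ is a multiple of the regular representation.

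For a cyclic group of odd order, the multisignature is injective on $L^s_{4i}$ (see \cite[Section 13A]{Wall} and \cite{Bak}). It follows that $z$ comes from $L_{24}(\bfZ)$, which acts on the structure set through the finite group $bP_{24}$. So at most $|bP_{24}|$ of our structures have a given normal invariant.
\end{proof}

\begin{proof}[Proof of the Proposition]
Suppose that $\nu$ vanishes on $F\langle k\rangle$. By Lemma~\ref{lem:finite}, we may apply Lemma~\ref{lem:count} to the fibre of $\tau_{\le k}F$; call the resulting constant $\kappa_2$. Choose $J>\kappa_1+\kappa_2$, and let $m$ be as in Lemma~\ref{lem:arith}. The space $F\langle k\rangle$ is simply connected and has finitely generated homotopy groups, so it has a CW model with finite skeleta. Since $\ch(\iota)=\pm\nu=0$, there is an $n\ge1$ such that $n\iota$ vanishes on its $(2m-1)$-skeleton. None of these choices depends on $p$. Now let $p$ be a large admissible prime which does not divide $n$.

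A \emph{trivialised word} is a word $w$, not necessarily reduced, together with an equivariant diffeomorphism $C_w\cong N\times I$ relative to the boundary. It gives a section of $F$ over $B\Gamma\to B\bfT$, and concatenation corresponds to the product of sections.

Suppose that this section becomes trivial in $\tau_{\le k}F$. Then it lifts to $F\langle k\rangle$, so $n\iota$ vanishes on the lens space $S^{2m-1}/\Gamma\subset B\Gamma$. The $K$-theory of this lens space is $R(\Gamma)/(1-\chi)^m$, where $\chi$ is the representation of weight $1$ \cite[Section 2.7]{Atiyah}. Our family over it is the Borel construction of two invariant psc metrics on $S(V\oplus U)$. So $\iota$ is represented there by the equivariant index of $S(V\oplus U)\times[0,1]$. By the index theorem and the last part of Lemma~\ref{lem:eta}, the character of this index at the generator is $\pm\eta(w)$. As $p$ does not divide $n$, we conclude that $\eta(w)\in\varpi^m\cO$.

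The homotopy classes of sections of $\tau_{\le k}F$ over $B\Gamma$ form a group of order at most $p^{\kappa_2}$. The images of trivialised words form a submonoid of this finite group, and hence a subgroup. If $w$ and $w'$ have the same image, choose a trivialised word $w''$ whose image is inverse to it. Applying the previous paragraph to $ww''$ and $w'w''$ gives $\eta(w)\equiv\eta(w')$ modulo $\varpi^m\cO$. So modulo $\varpi^m\cO$, the homomorphism $\eta$ takes at most $p^{\kappa_2}$ values on $\cW_1$. By Lemma~\ref{lem:surgery}, it then takes at most $p^{\kappa_1+\kappa_2}<p^J$ values on $\ker\rho$. This contradicts Lemma~\ref{lem:arith}.
\end{proof}

\begin{rem}\label{rem:limits}
The homotopy groups in the Theorem are detected by an index which is twisted over $B\bfT$. We do not show that the ordinary index difference $\pi_i(\cR^{\Ric>0}(M))\to KO_{i+d+1}$ is rationally nontrivial in infinitely many degrees, and our argument does not decide this. It also says nothing about positive sectional curvature, since the metrics of Lemma~\ref{lem:geom} that we use have some negatively curved planes.
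\end{rem}

\begin{rem}
We have not tried to optimise the bound $23$. The dimension $14$ leaves room for the two blocks of weights in $V_{s,t}$, whose Pontrjagin classes are invisible over $S^9/\Gamma$. The dimension $10$ leaves room for the class $p_4(U)$, which is invisible over $S^{13}/\Gamma$. Choosing both congruent to $2$ modulo $4$ gives the finiteness used in Lemmas~\ref{lem:finite} and~\ref{lem:surgery}.
\end{rem}

\end{document}
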